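\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\DL}{\tilde{\Delta}}
\newcommand{\Rz}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Riesz transforms for the distinguished Laplacian]{Riesz transforms for the distinguished Laplacian on symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Symmetric spaces; distinguished Laplacian; Riesz transform; ground spherical function; vector-valued inequalities; weak type $(1,1)$}
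\thanks{{\em Math Subject Classification} 22E30, 42B20, 42B25, 43A85, 58J35.}

\begin{abstract}
Let $\DL$ be the distinguished Laplacian on the Iwasawa group of a symmetric space of noncompact type, with no restriction on the rank. We prove that the Riesz transform $\nabla\DL^{-1/2}$ is bounded on $L^p$ for every $1<p<\infty$. We also show, again in every rank, that its adjoint is not of weak type $(1,1)$. The main tool is a monotonicity property of the ground spherical function, which reduces the $L^p$ problem to vector-valued inequalities for positive operators.
\end{abstract}

\maketitle

\section{Introduction}

The $L^p$ boundedness of the Riesz transform of a left-invariant Laplacian on a Lie group is well understood in two opposite situations: when the group has polynomial growth~\cite{Al}, and when the Laplacian has a spectral gap~\cite{Lo}. Solvable groups of exponential growth lie between the two, since neither the doubling property nor a spectral gap is available. The model example is the distinguished Laplacian on the Iwasawa group of a symmetric space~\cite{Bo,CGGM}. Its Riesz transform has been studied since the 1990s, mostly in rank one. In this paper we solve the $L^p$ problem in arbitrary rank.

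Let $\X=G/K$ be a symmetric space of noncompact type, identified with the solvable factor $S=N(\exp\fa)$ of the Iwasawa decomposition of $G$. Let $\Delta$ be the positive Laplace--Beltrami operator, $\|\rho\|^2$ the bottom of its spectrum, and $\tilde\delta$ the modular function of $S$. The distinguished Laplacian is
\[
\DL=\tilde\delta^{1/2}\,(\Delta-\|\rho\|^2)\,\tilde\delta^{-1/2}.
\]
All Lebesgue spaces are taken with respect to the right Haar measure of $S$. If $\nabla$ is the Riemannian gradient, then $\DL=\nabla^*\nabla$, so that the Riesz transform $\Rz=\nabla\DL^{-1/2}$ is an isometry on $L^2$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\X$ be any symmetric space of noncompact type, and suppose $1<p<\infty$. Then $\Rz$ is bounded on $L^p$, and
\[
\|\nabla v\|_p\asymp_p\|\DL^{1/2}v\|_p,\qquad v\in C_c^\infty(S).
\]
\end{theorem}

On the affine group of the line, the first results are due to Sj\"ogren~\cite{Sj} and to Gaudry and Sj\"ogren~\cite{GS}. Hebisch and Steger~\cite{HS} treated the range $1<p\le2$ on real hyperbolic spaces by a Calder\'on--Zygmund theory adapted to exponential growth; see~\cite{He,MV} for extensions to other solvable groups. That theory does not reach $p>2$, and in fact $\Rz^*$ need not map the associated Hardy space to $L^1$~\cite{SV}. The range $p>2$ was obtained by Martini~\cite{Ma} for real hyperbolic spaces, by Martini and Plewa~\cite{MP} for rank one extensions of Carnot groups, and by Liu and Martini~\cite{LM} for Damek--Ricci spaces, which include the symmetric spaces of rank one. These proofs rest on operator-valued multiplier theorems for commuting operators on $N$. In higher rank the sums of squares on $N$ attached to the various roots do not commute in general, and we are not aware of any previous result for $p>2$ on an irreducible space of rank at least two. The range $p>2$ is thus the new part of Theorem~\ref{thm:main}, although the proof covers $p\le2$ as well.

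One might hope to deduce the case $p>2$ from a weak type $(1,1)$ estimate for $\Rz^*$. On real hyperbolic spaces such an estimate holds for the components of $\Rz^*$ in the directions of $N$~\cite{GS,Ma}, while the remaining component was left open in~\cite{Ma}. Our second result gives a negative answer in every rank.

\begin{theorem}\label{thm:endpoint}
Let $\X$ be any symmetric space of noncompact type. There is no constant $C$ such that
\[
\|\DL^{1/2}u\|_{1,\infty}\le C\,\|\nabla u\|_1,\qquad u\in C_c^\infty(S).
\]
In particular, since $\Rz^*\nabla u=\DL^{1/2}u$, the operator $\Rz^*$ is not of weak type $(1,1)$.
\end{theorem}

By contrast, the inequality in Theorem~\ref{thm:endpoint} holds on doubling manifolds which support an $L^1$ Poincar\'e inequality~\cite{AC}.

\smallskip

Our argument has features in common with the work of Bruno and Papageorgiou~\cite{BP} on pointwise convergence to initial data. They separate a local part, where the geometry is doubling, from a global part. They control the latter by comparing a kernel with its translates through the product formula for the ground spherical function $\varphi_0$, and carry the comparison over to $\DL$ by conjugating with $\tilde\delta^{1/2}$; see~\cite[Sections 5 and 7]{BP}. We observe that, for translations in the positive Weyl chamber, the conjugation cancels the constant in this comparison exactly. The comparison then becomes a monotonicity property, and can be differentiated. As a result, the derivatives along the chamber of suitable averaging operators have a sign, up to an error dominated by the Poisson semigroup.

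This positivity allows us to pass back and forth between maximal and vector-valued inequalities, by the bootstrap of Nagel, Stein and Wainger~\cite{NSW}, in the form given by Duoandikoetxea and Rubio de Francia~\cite{DR}. The almost orthogonality needed in $L^2$ comes from a translation argument which Savar\'e~\cite{Sa} used for elliptic equations in Lipschitz domains. No harmonic analysis on $N$ is involved.

\smallskip

The paper is organized as follows. Section~\ref{sec:setting} fixes the notation and states the known results that we use, and Section~\ref{sec:vv} collects some vector-valued inequalities. In Section~\ref{sec:kernels} we prove the monotonicity property and introduce the averaging operators. Their derivatives are estimated in Section~\ref{sec:square}. Theorems~\ref{thm:main} and~\ref{thm:endpoint} are proved in Sections~\ref{sec:riesz} and~\ref{sec:endpoint} respectively.

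\section{Symmetric spaces and the distinguished Laplacian}\label{sec:setting}

We refer to~\cite{Hel,AJ} for the background. The group $G$ is connected, noncompact and semisimple with finite center, and $G=N(\exp\fa)K$ is an Iwasawa decomposition. We write $A(x)\in\fa$ for the middle component of $x\in G$, and $|x|=d(xK,eK)$, where $d$ is the Riemannian distance. Then $\|A(x)\|\le|x|$. Let $\fa^+$ be the positive Weyl chamber, $\Sigma^+$ the set of positive roots, $\Sigma_r^+$ the set of the indivisible ones, and $\rho\in\fa^+$ the half-sum of the positive roots with multiplicities. We put $\ell=\dim\fa$ and $\nu=\ell+2|\Sigma_r^+|$. The constants implicit in $\lesssim$ and $\asymp$ may depend on $\X$ and on the Lebesgue exponents.

Define
\[
\psi(x)=\e^{\langle\rho,A(x)\rangle},\qquad x\in G.
\]
This function is right-$K$-invariant, it equals $\tilde\delta^{-1/2}$ on $S$, and
\begin{equation}\label{character}
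\psi(sx)=\psi(s)\psi(x),\qquad s\in S,\ x\in G.
\end{equation}
By Kostant's convexity theorem~\cite{Ko}, $A(k\exp Z)$ lies in the convex hull of the Weyl group orbit of $Z\in\fa$. Hence
\begin{equation}\label{kostant}
\psi(k\exp Z)\le\psi(\exp Z),\qquad k\in K,\ Z\in\overline{\fa^+}.
\end{equation}

We write the points of $S$ as $n\exp a$, or as $(n,a)\in N\times\fa$. The right Haar measure is $\dd\varrho=\dd n\,\dd a$, and the Riemannian measure is the left Haar measure $\dd\mu=\psi^{-2}\,\dd\varrho$. We set $L^p=L^p(S,\varrho)$. The right translations $\tau_gf(x)=f(xg)$, $g\in S$, are isometries of $L^p$. For $h\in\fa$ we abbreviate $\tau_{\exp h}$ to $\tau_h$, so that $\tau_hf(n,a)=f(n,a+h)$.

Choose an orthonormal basis $(H_i)$ of $\fa$, and an orthonormal basis $(X_j)$ of the Lie algebra $\fn$ of $N$ such that $X_j$ lies in the root space of some $\alpha_j\in\Sigma^+$. As left-invariant vector fields on $S$, an element $Z\in\fa$ acts as the derivative in the variable $a$ in the direction $Z$, while
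\[
X_j=\e^{\langle\alpha_j,a\rangle}X_j^N,
\]
where $X_j^N$ is the corresponding left-invariant field on $N$. With $\nabla_\fa=(H_i)$ and $\nabla_\fn=(X_j)$, one has (see~\cite{Bo,CGGM})
\[
\nabla=(\nabla_\fa,\nabla_\fn),\qquad \DL=-\sum\nolimits_iH_i^2-\sum\nolimits_jX_j^2 .
\]
The operator $\DL$ is self-adjoint and injective on $L^2$. The domain of $\DL^{1/2}$ consists of the $u\in L^2$ with $\nabla u\in L^2$, and $\|\DL^{1/2}u\|_2=\|\nabla u\|_2$.

\subsection{Spherical functions and the Poisson kernel}
The spherical functions are
\begin{equation}\label{spherical}
\varphi_\lambda(x)=\int_K\e^{\langle i\lambda+\rho,A(kx)\rangle}\,\dd k,\qquad\lambda\in\fa .
\end{equation}
In particular,
\begin{equation}\label{philip}
|\varphi_\lambda(x)|\le\varphi_0(x),\qquad|\varphi_\lambda(x)-\varphi_0(x)|\le\|\lambda\|\,|x|\,\varphi_0(x).
\end{equation}
The product formula~\cite[Ch.~III, Theorem 1.1]{Hel} reads
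\begin{equation}\label{product}
\varphi_0(y^{-1}x)=\int_K\psi(kx)\,\psi(ky)\,\dd k,\qquad x,y\in G.
\end{equation}
On $\overline{\fa^+}$ one has $\varphi_0(\exp H)\asymp\e^{-\langle\rho,H\rangle}\prod_{\alpha\in\Sigma_r^+}(1+\langle\alpha,H\rangle)$, by~\cite[Proposition 2.2.12]{AJ}. Integration in Cartan coordinates then gives
\begin{equation}\label{phimass}
\int_{|x|\le r}\varphi_0^2\,\dd\mu\asymp r^\nu,\qquad r\ge1/2 .
\end{equation}

The convolution kernel of $\exp(-t(\Delta-\|\rho\|^2)^{1/2})$ is comparable to $t(t+|x|)^{-\nu-1}\varphi_0(x)$, uniformly in $t\ge1$ and $x\in G$. This is due to Anker and Ji~\cite{AJ}; see also~\cite[Proposition 3.1(ii)]{BP} with $\sigma=1/2$. If we define
\[
\Phi(x,y)=\frac{\varphi_0(y^{-1}x)}{\psi(x)\psi(y)},\qquad x,y\in S,
\]
then conjugation by $\psi$ shows that, for $f\ge0$ and $t\ge1$,
\begin{equation}\label{poisson}
t^{-\nu}\int_{d(x,y)\le t}\Phi(x,y)f(y)\,\dd\varrho(y)\lesssim\e^{-t\DL^{1/2}}f(x).
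\end{equation}

\subsection{The heat semigroup and the local Riesz transform}
The operators $P_t=\e^{-t\DL}$ form a symmetric Markov semigroup. For $1<p<\infty$, let $\mathcal D_p$ be the space of functions which belong to the domain of $\DL$ both on $L^2$ and on $L^p$. It contains $C_c^\infty(S)$. We use three classical facts, each valid for $1<p<\infty$.

\begin{itemize}
\item[(F1)] The operators $f\mapsto\sup_{t>0}|P_tf|$ and $f\mapsto\sup_{t>0}|\e^{-t\DL^{1/2}}f|$ are bounded on $L^p$~\cite[Ch.~III]{St}.
\item[(F2)] There is $\omega_p<\pi/2$ such that $\|m(\DL)\|_{p\to p}\lesssim\sup|m|$ for every bounded holomorphic function $m$ on the sector $|\arg z|<\omega_p$~\cite{Co}.
\item[(F3)] One has $\|\nabla v\|_p\lesssim\|\DL^{1/2}v\|_p+\|v\|_p$ for all $v\in\mathcal D_p$.
\end{itemize}

Fact (F3) is the local part of Theorem~\ref{thm:main}. It is a case of Bakry's theorem~\cite{Ba}, because the curvature tensor $\mathrm{Ric}-2\,\mathrm{Hess}\log\psi$ of $\DL$ is left-invariant, hence bounded below. See also~\cite{BPTV}.

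\section{Vector-valued inequalities}\label{sec:vv}

For a sequence of functions we write $\|(f_k)\|_{L^p(\ell^2)}=\|(\sum_k|f_k|^2)^{1/2}\|_p$.

\begin{definition}
A sequence of operators $(U_k)$ is \emph{$\ell^2$-bounded on $L^p$} if
\[
\|(U_kf_k)\|_{L^p(\ell^2)}\lesssim\|(f_k)\|_{L^p(\ell^2)}.
\]
A \emph{convolution operator} is an operator of the form $B=\int_S\tau_g\,\dd\sigma(g)$, where $\sigma$ is a finite real measure. Its \emph{mass} is $\sigma(S)$, and it is \emph{positive} if $\sigma\ge0$.
\end{definition}

Termwise sums and products of $\ell^2$-bounded sequences are $\ell^2$-bounded. A convolution operator is bounded on every $L^p$. Its adjoint corresponds to the image of $\sigma$ under inversion, so taking adjoints preserves mass and positivity. The operators $P_t$ and $\e^{-t\DL^{1/2}}$ are positive convolution operators of mass one.

\begin{lemma}\label{lem:duality}
Suppose $1<q<\infty$, and let $(B_k)$ be positive convolution operators with bounded masses. If $f\mapsto\sup_kB_k|f|$ is bounded on $L^{q'}$, then $(B_k^*)$ is $\ell^2$-bounded on $L^{2q}$, and $(B_k)$ is $\ell^2$-bounded on $L^{(2q)'}$.
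\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality gives $|B_k^*f|^2\lesssim B_k^*|f|^2$. Hence, for $u\ge0$,
\[
\int\sum_k|B_k^*f_k|^2\,u\,\dd\varrho\lesssim\int\sum_k|f_k|^2\,\sup_jB_ju\,\dd\varrho\lesssim\|(f_k)\|_{L^{2q}(\ell^2)}^2\|u\|_{q'} .
\]
This proves the first assertion, and the second is its dual.
\end{proof}

We need two Littlewood--Paley decompositions. The first is adapted to $\DL$. Put
\[
F(z)=\e^{-z}-\e^{-4z},\qquad\tilde F(z)=z^{-1/2}F(z),\qquad Q_j=F(4^j\DL),\qquad\tilde Q_j=\tilde F(4^j\DL).
\]
Then $\sum_{j\in\Z}Q_j=I$ strongly on $L^2$. By (F2), all finite sums $\sum\pm Q_j$ and $\sum\pm\tilde Q_j$ are uniformly bounded on $L^p$. Khintchine's inequality yields
\begin{equation}\label{LP1}
\|(Q_jf)\|_{L^p(\ell^2)}+\|(\tilde Q_jf)\|_{L^p(\ell^2)}\lesssim\|f\|_p,\qquad1<p<\infty.
\end{equation}

The second decomposition acts on the variable $a$ only. Let
\[
\Lambda_j=\int_\fa2^{-j\ell}\phi(2^{-j}h)\,\tau_h\,\dd h,\qquad j\in\Z,
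\]
where $\phi$ is a real even Schwartz function whose Fourier transform is supported in an annulus and satisfies $\sum_j\widehat\phi(2^j\xi)^2=1$ for $\xi\ne0$. The $\Lambda_j$ are self-adjoint, and $\sum_j\Lambda_j^2=I$ strongly on $L^2$. Since $\varrho$ is a product measure, the Euclidean theory and Fubini's theorem give
\begin{equation}\label{LP2}
\|(\Lambda_j^2f)\|_{L^p(\ell^2)}\lesssim\|f\|_p,\qquad1<p<\infty.
\end{equation}

\section{A family of almost monotone kernels}\label{sec:kernels}

The next lemma sharpens the comparison between translates of $\varphi_0$ used in~\cite[Section 5]{BP}.

\begin{lemma}\label{lem:monotone}
Suppose $x,y\in S$ and $Z\in\overline{\fa^+}$. Then $\Phi(x\exp Z,y)\le\Phi(x,y)$.
\end{lemma}

\begin{proof}
Given $k\in K$, write $kx=sk'$ with $s\in S$ and $k'\in K$. By~\eqref{character} and~\eqref{kostant},
\[
\psi(kx\exp Z)=\psi(s)\,\psi(k'\exp Z)\le\psi(kx)\,\psi(\exp Z).
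\]
Thus~\eqref{product} gives $\varphi_0(y^{-1}x\exp Z)\le\psi(\exp Z)\,\varphi_0(y^{-1}x)$. On the other hand, $\psi(x\exp Z)=\psi(x)\psi(\exp Z)$ because $x\in S$.
\end{proof}

Fix $w\in C_c^\infty((-1,1))$ with $0\le w\le1$ and $w=1$ on $[-\frac12,\frac12]$. For $r\ge1$ define
\[
M_rf(x)=c_r\int_Sw\Big(\frac{d(x,y)}r\Big)\Phi(x,y)f(y)\,\dd\varrho(y),\qquad c_r^{-1}=\int_\X w\Big(\frac{|x|}r\Big)\varphi_0(x)^2\,\dd\mu(x).
\]
By~\eqref{phimass}, $c_r\asymp r^{-\nu}$.

\begin{proposition}\label{prop:M}
Suppose $r\ge1$. Then the following holds.
\begin{enumerate}
\item $M_r$ is a self-adjoint positive convolution operator of mass one, with a smooth density supported in $\{|g|\le r\}$. If $Y$ is a left-invariant vector field, then $YM_r$ is a convolution operator of mass zero, whose measure is supported in the same set.
\item A unitary map independent of $r$ turns $\DL$ and $M_r$ into multiplication by $\|\lambda\|^2$ and by a function $m_r(\lambda)$ respectively, where $\lambda\in\fa$ and
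\[
|m_r(\lambda)|\le1,\qquad|1-m_r(\lambda)|\le r\|\lambda\|.
\]
In particular, the $M_r$ commute with each other and with the functions of $\DL$.
\item There is $C_0$, independent of $r$, such that for all $f\ge0$ and all unit vectors $Z\in\overline{\fa^+}$
\[
M_rf\le C_0\,\e^{-r\DL^{1/2}}f,\qquad r\,ZM_rf\le C_0\,\e^{-r\DL^{1/2}}f .
\]
\end{enumerate}
\end{proposition}

Note that the last inequality is one-sided.

\begin{proof}
The kernel of $M_r$ is symmetric by~\eqref{product}. The substitution $y=xg$ gives
\[
M_rf(x)=c_r\int_Sf(xg)\,w(|g|/r)\,\varphi_0(g)\,\psi(g)\,\dd\mu(g).
\]
When computing the mass we may replace $\psi$ by its average under $K$, which is $\varphi_0$ by~\eqref{spherical}. So the mass is one. Differentiating the kernel shows that $YM_r$ is a convolution operator with the stated support, and its mass is $YM_r1=0$. This proves (1).

The unitary map $f\mapsto\psi f$ from $L^2$ to $L^2(\X,\mu)$ turns $\DL$ into $\Delta-\|\rho\|^2$. It turns $M_r$ into right convolution with the bi-$K$-invariant function $c_rw(|\cdot|/r)\varphi_0$. After the Helgason--Fourier transform~\cite[Ch.~III, \S1]{Hel}, these operators become multiplication by $\|\lambda\|^2$ and by
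\[
m_r(\lambda)=c_r\int_\X w(|x|/r)\,\varphi_0(x)\,\varphi_{-\lambda}(x)\,\dd\mu(x).
\]
Now (2) follows from~\eqref{philip}.

The first inequality in (3) follows from~\eqref{poisson}. For the second, differentiate in $x$ under the integral sign. By Lemma~\ref{lem:monotone}, $Z_x\Phi(x,y)\le0$. Since the distance is $1$-Lipschitz,
\[
Z_x\Big[w\Big(\frac{d(x,y)}r\Big)\Phi(x,y)\Big]\le\frac{\|w'\|_\infty}r\,\mathbf 1_{\{d(x,y)\le r\}}\,\Phi(x,y),
\]
and~\eqref{poisson} applies again.
\end{proof}

\section{Square function estimates}\label{sec:square}

Fix a unit vector $Z\in\overline{\fa^+}$. For integers $k\ge0$ define
\[
W_k=M_{2^k}P_{4^k},\qquad T_k=2^kZW_k,\qquad E_k=C_0\,\e^{-2^k\DL^{1/2}}P_{4^k}.
\]
The operators $W_k$ and $E_k$ are positive and self-adjoint, and $W_k|f|\le E_k|f|$. By (F1), $f\mapsto\sup_kE_k|f|$ is bounded on $L^p$ for $1<p<\infty$. Lemma~\ref{lem:duality} then shows that
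\begin{equation}\label{WE}
(W_k)\text{ and }(E_k)\text{ are $\ell^2$-bounded on }L^p,\qquad1<p<\infty.
\end{equation}
Moreover, by Proposition~\ref{prop:M},
\begin{equation}\label{positive}
E_k-T_k\text{ and }E_k-T_k^*\text{ are positive convolution operators of mass }C_0.
\end{equation}
The purpose of this section is to establish the next estimate.

\begin{proposition}\label{prop:square}
Suppose $1<p<\infty$. For every finite sequence $(g_k)$ in $L^p$,
\[
\Big\|\sum\nolimits_kT_kg_k\Big\|_p\lesssim\|(g_k)\|_{L^p(\ell^2)}.
\]
\end{proposition}

\subsection{Almost orthogonality}
We begin with a gain of half a derivative along $\fa$. The argument follows~\cite{Sa}.

\begin{lemma}\label{lem:half}
If $u$ is in the $L^2$ domain of $\DL$ and $h\in\fa$, then
\[
\|(\tau_h-I)\nabla_\fa u\|_2^2\lesssim\|h\|\,\|\DL u\|_2\,\|\nabla u\|_2 .
\]
\end{lemma}

\begin{proof}
Assume first that $h\in\overline{\fa^+}$. Since $\nabla_\fa\tau_h=\tau_h\nabla_\fa$ and $X_j\tau_h=\e^{-\langle\alpha_j,h\rangle}\tau_hX_j$, we have $\|\nabla\tau_hu\|_2\le\|\nabla u\|_2$. With $v=\tau_hu-u$, this inequality reads
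\[
\|\nabla v\|_2^2+2\operatorname{Re}\langle\DL u,v\rangle\le0.
\]
Therefore $\|\nabla_\fa v\|_2^2\le2\|\DL u\|_2\|v\|_2\le2\|h\|\,\|\DL u\|_2\|\nabla u\|_2$.

A general $h$ can be written as $h_1-h_2$ with $h_i\in\overline{\fa^+}$ and $\|h_i\|\lesssim\|h\|$. It suffices then to note that $\tau_h-I=\tau_{-h_2}[(\tau_{h_1}-I)-(\tau_{h_2}-I)]$.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $(U_k,D_j)$ stand either for $(T_k,Q_j)$ or for $(T_k^*,\Lambda_j^2)$. Then
\[
\sum_{k\ge0}\|U_kD_{k+m}f\|_2^2\lesssim2^{-|m|}\|f\|_2^2,\qquad m\in\Z.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:M}(2), $\|T_kg\|_2\le\|(4^k\DL)^{1/2}P_{4^k}g\|_2$. For $z>0$, both $z\e^{-2z}$ and $F(z)^2$ are bounded by a multiple of $\gamma(z)=\min(z,1/z)$, and
\[
\sum_{k\in\Z}\gamma(4^kz)\,\gamma(4^{k+m}z)\lesssim(1+|m|)\,4^{-|m|}.
\]
The first case follows from the spectral theorem.

For the second case, it is enough to prove that $\|\Lambda_jT_k\|_{2\to2}\lesssim2^{-|j-k|/2}$, because $\sum_j\|\Lambda_jf\|_2^2=\|f\|_2^2$. If $j\ge k$, this follows from $\|\Lambda_jZ\|_{2\to2}\lesssim2^{-j}$ and $\|W_k\|_{2\to2}\le1$. Suppose $j<k$. We have $\|\DL W_k\|_{2\to2}\lesssim4^{-k}$ and $\|\nabla W_k\|_{2\to2}\lesssim2^{-k}$, so Lemma~\ref{lem:half} gives
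\[
\|(\tau_h-I)T_k\|_{2\to2}\lesssim(2^{-k}\|h\|)^{1/2}.
\]
As $\phi$ has integral zero,
\[
\|\Lambda_jT_k\|_{2\to2}\lesssim\int_\fa2^{-j\ell}|\phi(2^{-j}h)|\,(2^{-k}\|h\|)^{1/2}\,\dd h\lesssim2^{(j-k)/2}.\qedhere
\]
\end{proof}

\subsection{The bootstrap}
We now combine Lemma~\ref{lem:orth} with~\eqref{positive}, in the manner of~\cite{NSW,DR}.

\begin{proof}[Proof of Proposition~\ref{prop:square}]
Let $(U_k,D_j)$ be either of the pairs in Lemma~\ref{lem:orth}, and consider the estimate
\begin{equation}\label{SF}
\|(U_kf)\|_{L^p(\ell^2)}\lesssim\|f\|_p .
\end{equation}
By duality, we must prove~\eqref{SF} for $U_k=T_k^*$ and all $1<p<\infty$.

\smallskip

\emph{Step 1. Estimate~\eqref{SF} holds for $p=2$. If $(U_k)$ is $\ell^2$-bounded on $L^s$ for some $1<s<\infty$, then~\eqref{SF} holds for all $p$ strictly between $2$ and $s$.}

For $f\in L^2$ we have $(U_kf)_k=\sum_{m\in\Z}\mathcal S_mf$, where $\mathcal S_mf=(U_kD_{k+m}f)_k$. By Lemma~\ref{lem:orth}, $\mathcal S_m$ maps $L^2$ to $L^2(\ell^2)$ with norm $O(2^{-|m|/2})$. Under the stated assumption, \eqref{LP1} and~\eqref{LP2} show that $\mathcal S_m$ maps $L^s$ to $L^s(\ell^2)$ uniformly in $m$. By interpolation, its norm from $L^p$ to $L^p(\ell^2)$ decays exponentially in $|m|$, and we can sum.

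\smallskip

\emph{Step 2. Estimate~\eqref{SF} holds for $1<p\le2$, for both choices of $U_k$.}

Suppose that it holds for $p=q'$, where $q\ge2$. The operators $B_k=E_k-U_k$ are positive by~\eqref{positive}, and
\begin{equation}\label{maxB}
\sup_kB_k|f|\le\sup_kE_k|f|+\Big(\sum_k\big|U_k|f|\big|^2\Big)^{1/2}.
\end{equation}
Hence their maximal operator is bounded on $L^{q'}$. By Lemma~\ref{lem:duality}, $(B_k)$ is $\ell^2$-bounded on $L^{(2q)'}$, and by~\eqref{WE} so is $(U_k)$. Step 1 now gives~\eqref{SF} for $(2q)'<p\le2$, in particular for $p=(3q/2)'$. Starting from $q=2$ and iterating, we reach every $p\in(1,2]$.

\smallskip

\emph{Step 3. Estimate~\eqref{SF} holds for $U_k=T_k^*$ and $2<p<\infty$.}

By Step 2 and~\eqref{maxB} with $U_k=T_k$, the operator $f\mapsto\sup_k(E_k-T_k)|f|$ is bounded on $L^p$ for $1<p\le2$. It is bounded on $L^\infty$ by~\eqref{positive}, hence on $L^p$ for all $p>1$. By Lemma~\ref{lem:duality} and~\eqref{WE}, $(T_k^*)$ is $\ell^2$-bounded on $L^s$ for all $2<s<\infty$. Step 1 concludes the proof.
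\end{proof}

\section{Boundedness of the Riesz transform}\label{sec:riesz}

Fix $1<p<\infty$ throughout this section. Choose $1<s<\infty$ and $\theta\in(0,1]$ with $1/p=\theta/2+(1-\theta)/s$, and then an integer $\kappa>1/\theta$. To reconstruct a function from its averages we use high powers of $I-W_k$, a device familiar from~\cite{ACDH}. Set
\[
\Theta_k=(I-W_k)^\kappa,\qquad V_k=\sum_{i=0}^{\kappa-1}(I-W_k)^i,\qquad\text{so that}\quad I-\Theta_k=W_kV_k .
\]
By~\eqref{WE}, $(\Theta_k)$ and $(V_k)$ are $\ell^2$-bounded on $L^q$ for all $1<q<\infty$. These operators, like $M_r$, commute with $P_t$, and therefore preserve $\mathcal D_p$.

\begin{lemma}\label{lem:theta}
If $v\in\mathcal D_p$, then $\|(2^{-k}\Theta_kv)_{k\ge0}\|_{L^p(\ell^2)}\lesssim\|\DL^{1/2}v\|_p$.
\end{lemma}

\begin{proof}
Let $f=\DL^{1/2}v$. Since $Q_jv=2^j\tilde Q_jf$,
\[
2^{-k}\Theta_kv=\sum_{m\in\Z}2^m\,\Theta_k\tilde Q_{k+m}f .
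\]
By~\eqref{LP1}, the maps $f\mapsto(\Theta_k\tilde Q_{k+m}f)_k$ are bounded from $L^q$ to $L^q(\ell^2)$ uniformly in $m$, for each $1<q<\infty$. This takes care of the terms with $m<0$.

Suppose $m\ge0$. By Proposition~\ref{prop:M}(2), the multiplier of $I-W_k$ has modulus at most $2^{k+1}\|\lambda\|$. Since
\[
\sum_{k\in\Z}(4^kz)^\kappa\,\tilde F(4^{k+m}z)^2\lesssim4^{-m\kappa},\qquad z>0,
\]
the above map has norm $O(2^{-m\kappa})$ when $q=2$. Interpolating with $q=s$, we find that its norm is $O(2^{-m\kappa\theta})$ when $q=p$. The series converges because $\kappa\theta>1$.
\end{proof}

We can now estimate the derivatives along $\fa$.

\begin{proposition}\label{prop:vertical}
If $v\in\mathcal D_p$, then $\|\nabla_\fa v\|_p\lesssim\|\DL^{1/2}v\|_p$.
\end{proposition}

\begin{proof}
The chamber spans $\fa$, so it suffices to estimate $Zv$ for a unit vector $Z\in\overline{\fa^+}$. As the $\Theta_k$ commute,
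\[
\Theta_{k+1}-\Theta_k=(I-\Theta_k)\Theta_{k+1}-(I-\Theta_{k+1})\Theta_k .
\]
Moreover $Z(I-\Theta_k)=2^{-k}T_kV_k$. Summing over $0\le k<J$, we get
\[
Z\Theta_Jv=Z\Theta_0v+\sum_{k=0}^{J-1}T_kV_k\big(2^{-k}\Theta_{k+1}v\big)-\sum_{k=1}^{J}T_kV_k\big(2^{-k}\Theta_{k-1}v\big).
\]
By Proposition~\ref{prop:square}, the $\ell^2$-boundedness of $(V_k)$ and Lemma~\ref{lem:theta}, both sums have $L^p$ norm at most $C\|\DL^{1/2}v\|_p$, with $C$ independent of $J$. The first term is the local part: by (F3) and Lemma~\ref{lem:theta},
\[
\|Z\Theta_0v\|_p\lesssim\|\Theta_0\DL^{1/2}v\|_p+\|\Theta_0v\|_p\lesssim\|\DL^{1/2}v\|_p .
\]
Finally, $P_t\to0$ strongly on $L^2$ as $t\to\infty$, so that
\[
\|Z(v-\Theta_Jv)\|_2\le\|V_JW_J\DL^{1/2}v\|_2\to0\qquad\text{as }J\to\infty.
\]
Fatou's lemma, applied along a subsequence, gives the claim.
\end{proof}

The derivatives along $N$ are controlled by those along $\fa$, because conjugation by $\exp(-t\rho)$ contracts $N$.

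\begin{proposition}\label{prop:horizontal}
If $v\in\mathcal D_p$, then $\|\nabla v\|_p\lesssim\|\nabla_\fa v\|_p+\|\DL^{1/2}v\|_p$.
\end{proposition}

\begin{proof}
Put $\omega(v)=\sup\{\|\tau_gv-v\|_p:g\in S,\ |g|\le1\}$. By Proposition~\ref{prop:M}(1),
\[
\|\nabla M_1v\|_p+\|(I-M_1)v\|_p\lesssim\omega(v).
\]
Applying (F3) to $(I-M_1)v$, we obtain
\begin{equation}\label{modulus}
\|\nabla v\|_p\lesssim\omega(v)+\|\DL^{1/2}v\|_p .
\end{equation}
If $|g|\le1$, then $g=\exp Y\exp h$ with $Y\in\fn$, $h\in\fa$ and $\|Y\|+\|h\|\lesssim1$. For $t\ge1$ we have
\[
g=\exp(t\rho)\,\exp(Y_t)\,\exp(h-t\rho),\qquad Y_t=\operatorname{Ad}(\exp(-t\rho))Y,
\]
and $\|Y_t\|\le\e^{-ct}\|Y\|$ with $c=\min_{\alpha\in\Sigma^+}\langle\alpha,\rho\rangle>0$. Since right translations are isometries, we may estimate the three factors separately, and get
\[
\omega(v)\lesssim t\,\|\nabla_\fa v\|_p+\e^{-ct}\|\nabla_\fn v\|_p
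\]
uniformly in $t\ge1$. The last norm is finite by (F3). For a large fixed $t$, the last term can therefore be absorbed into the left-hand side of~\eqref{modulus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:vertical} and~\ref{prop:horizontal}, $\|\nabla v\|_p\lesssim\|\DL^{1/2}v\|_p$ for $v\in\mathcal D_p$. If $f\in L^2\cap L^p$ and $0<\varepsilon<1$, then $v=\DL^{-1/2}(P_\varepsilon-P_{1/\varepsilon})f$ belongs to $\mathcal D_p$ by (F2). Hence
\[
\|\Rz(P_\varepsilon-P_{1/\varepsilon})f\|_p\lesssim\|f\|_p .
\]
As $\varepsilon\to0$ the function on the left tends to $\Rz f$ in $L^2$, so $\|\Rz f\|_p\lesssim\|f\|_p$. This holds for every $1<p<\infty$, so $\Rz^*$ is bounded on $L^p$ too. The reverse inequality follows from $\DL^{1/2}v=\Rz^*\nabla v$.
\end{proof}

\section{Failure of the endpoint estimate for the adjoint}\label{sec:endpoint}

This last section does not depend on Sections~\ref{sec:vv}--\ref{sec:riesz}. We add up $J$ non-negative functions, each supported over a sparse periodic subset of $N$ and below a certain height. The sum vanishes on a large set. From there the diffusion can nevertheless reach every summand, by first climbing above the corresponding height, and the contributions form a harmonic series.

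Let $\alpha$ be a simple root, and label the basis of $\fn$ so that $\alpha_1=\alpha$. Define $z(\exp\sum_jy_jX_j)=y_1$. Since $[\fn,\fn]$ is contained in the sum of the non-simple root spaces, $z$ is a homomorphism from $N$ to $\R$. Thus $X_1^Nz=1$, and $X_j^Nz=0$ for $j\ne1$.

Let $(n_t,a_t)$ be the diffusion generated by $-\DL$ and started at $(n,a)$, so that $P_tf(n,a)=\mathbb E f(n_t,a_t)$. Then $a_t=a+b_t$, where $b$ is a Brownian motion on $\fa$ with generator $\sum_iH_i^2$. Conditionally on $b$, the variable $z(n_t)$ is Gaussian, with variance
\begin{equation}\label{variance}
2\int_0^t\e^{2\langle\alpha,a_s\rangle}\,\dd s .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:endpoint}]
Let $J\ge10$ be an integer and $D=J^2/\|\alpha\|$. A further parameter $L$ will be taken large in terms of $J$. Implicit constants are independent of both $J$ and $L$. Choose smooth functions with values in $[0,1]$ as follows:
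\begin{itemize}
\item $\eta$ on $\fa$, equal to $1$ for $\|a\|\le2$ and to $0$ for $\|a\|\ge3$;
\item $\vartheta$ on $\R$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$;
\item $\beta$ on $\R$, the $10J$-periodization of a fixed function supported in $[-1,2]$ and equal to $1$ on $[0,1]$;
\item $\chi$ on $N$, compactly supported and equal to $1$ in a neighbourhood of the set $\Omega=\{\exp\sum_jy_jX_j:0\le y_j\le1\}$.
\end{itemize}
Put $\chi_L(n)=\chi(\exp(-L\rho)\,n\exp(L\rho))$ and $\Omega_L=\exp(L\rho)\,\Omega\exp(-L\rho)$. In exponential coordinates the Haar measure of $N$ is Lebesgue measure, and $\Omega_L$ is a box whose sides tend to infinity with $L$. We denote its measure by $|\Omega_L|$. Define $u=\sum_{i=1}^Ju_i\in C_c^\infty(S)$, where
\[
u_i(n,a)=\chi_L(n)\,\eta(a/D)\,\beta\big(\e^{-iJ}z(n)\big)\,\vartheta\big(\langle\alpha,a\rangle-iJ\big).
\]

\emph{The gradient.} For $L$ large, the part of the support of $\chi_L$ on which $\e^{-iJ}z(n)$ lies in the support of $\beta$ has measure $O(|\Omega_L|/J)$. Hence the terms of $\nabla u_i$ in which $\eta$ or $\vartheta$ is differentiated have $L^1$ norm $O(D^{\ell-1}|\Omega_L|/J)$. The same holds when $\beta$ is differentiated, because this produces the factor $\e^{\langle\alpha,a\rangle-iJ}$, whose integral over $\{\|a\|\le3D,\ \langle\alpha,a\rangle\le iJ+1\}$ is $O(D^{\ell-1})$. Finally, $\nabla_\fn\chi_L\to0$ uniformly on $\{\|a\|\le3D\}$ as $L\to\infty$, so the remaining term is $o(|\Omega_L|)$ in $L^1$. Summing over $i$, we get for $L$ large
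\begin{equation}\label{gradu}
\|\nabla u\|_1\lesssim D^{\ell-1}|\Omega_L| .
\end{equation}

\emph{A large set where $u$ vanishes.} Let $\mathcal F$ be the set of the $(n,a)$ such that
\[
n\in\Omega_L,\quad\beta(\e^{-iJ}z(n))=0\ \text{ for }1\le i\le J,\quad\|a\|\le D,\quad0\le\langle\alpha,a\rangle\le J^2/2 .
\]
Each index $i$ excludes a proportion at most $3/(10J)+o(1)$ of $\Omega_L$, as $L\to\infty$. Therefore $\varrho(\mathcal F)\gtrsim D^\ell|\Omega_L|$ for $L$ large. Recall that
\[
\DL^{1/2}u=\frac1{2\sqrt\pi}\int_0^\infty(u-P_tu)\,\frac{\dd t}{t^{3/2}}.
\]
Since $u=0$ on $\mathcal F$ and $u_i\ge0$, almost everywhere on $\mathcal F$ we have
\begin{equation}\label{offsupport}
|\DL^{1/2}u|=\frac1{2\sqrt\pi}\sum_{i=1}^J\int_0^\infty P_tu_i\,\frac{\dd t}{t^{3/2}} .
\end{equation}

\emph{The lower bound.} Fix $(n,a)\in\mathcal F$ and put $d_i=iJ-\langle\alpha,a\rangle$, so that $d_i\le J^2$. We claim that, for $L$ large,
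\begin{equation}\label{claim}
P_tu_i(n,a)\gtrsim1/J\qquad\text{if }d_i\ge J\text{ and }d_i^2\le t\le2d_i^2 .
\end{equation}
Consider the event
\[
\langle\alpha,b_s\rangle\ge2d_i\ \text{ for all }s\in[t/3,2t/3],\qquad\langle\alpha,b_t\rangle\le0,\qquad\|b_t\|\le d_i/\|\alpha\| .
\]
By Brownian scaling, its probability is bounded below by a positive constant depending only on $\X$. On this event
\[
\eta(a_t/D)=\vartheta(\langle\alpha,a_t\rangle-iJ)=1,
\]
and by~\eqref{variance} the conditional variance of $\e^{-iJ}z(n_t)$ is at least $\frac23t\,\e^{2d_i}\ge(10J)^2$. A Gaussian variable with such a variance, reduced modulo $10J$, has density $\gtrsim1/J$ everywhere. Thus~\eqref{claim} holds if the factor $\chi_L$ is omitted from $u_i$.

To restore this factor, note that the law of $n^{-1}n_t$ does not depend on $n$, and that these laws form a tight family for $\|a\|\le D$ and $t\le2J^4$. Conjugation by $\exp(-L\rho)$ is an automorphism of $N$ which contracts compact sets to the identity. Hence the probability that $\chi_L(n_t)\ne1$ tends to zero as $L\to\infty$, uniformly in $n\in\Omega_L$ and in such $a$ and $t$. This proves~\eqref{claim}.

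The numbers $d_i\ge J$ form an arithmetic progression of step $J$, which starts in $[J,2J)$ and ends at $d_J\ge J^2/2$. By~\eqref{offsupport} and~\eqref{claim}, almost everywhere on $\mathcal F$,
\[
|\DL^{1/2}u|\gtrsim\frac1J\sum_{i:\,d_i\ge J}\frac1{d_i}\gtrsim\frac{\log J}{J^2}\asymp\frac{\log J}D .
\]
Together with~\eqref{gradu}, this gives
\[
\|\DL^{1/2}u\|_{1,\infty}\gtrsim(\log J)\,D^{\ell-1}|\Omega_L|\gtrsim(\log J)\,\|\nabla u\|_1 .
\]
Since $J$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
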